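# Topological mirror symmetry for Calabi–Yau complete intersections in Grassmannians and flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1997 Batyrev, Ciocan-Fontanine, Kim and van Straten conjectured an explicit mirror for every Calabi–Yau complete intersection in a Grassmannian. We prove that these varieties have mirror-dual stringy Hodge numbers in every dimension. The proof works for Rietsch's mirrors in all Lie types, and covers the anticanonical hypersurface of every flag variety.

## 1. Introduction

A *Calabi–Yau model* of a variety $Y$ is a normal projective variety $\bar Y$, birational to $Y$, with canonical singularities and $K_{\bar Y}\sim0$. Batyrev's stringy function $E_{st}(\bar Y;u,v)$ does not depend on the model [Ba1]. When it is a polynomial, one writes it as $\sum(-1)^{i+j}h^{i,j}_{st}u^iv^j$. If $\bar Y$ has a projective crepant resolution, the $h^{i,j}_{st}$ are its Hodge numbers.

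On the torus with coordinates $x_{ij}$, where $1\le i\le k$ and $1\le j\le m-k$, put $p_1=x_{11}$, $p_m=1/x_{k,m-k}$, and
$$p_i=\sum_j\frac{x_{ij}}{x_{i-1,j}}\quad(2\le i\le k),\qquad p_{k+j}=\sum_i\frac{x_{i,j+1}}{x_{ij}}\quad(1\le j<m-k).$$
Let $V\subset Gr(k,m)$ be a smooth complete intersection of degrees $d_1,\dots,d_r$ with $\sum d_j=m$, of dimension $d\ge1$. Choose a partition $\{1,\dots,m\}=A_1\sqcup\dots\sqcup A_r$ with $|A_j|=d_j$. The conjecture of [BCKS, §4.1] says that, for general $y\in\mathbb C^r$, a Calabi–Yau compactification of
$$Y=\Big\{\sum_{a\in A_j}p_a=y_j,\quad j=1,\dots,r\Big\}$$
gives a mirror of $V$. We prove the Hodge-number part of this conjecture.

**Theorem A.** *For general $y$, the variety $Y$ is irreducible and has a Calabi–Yau model $\bar Y$. The function $E_{st}(\bar Y)$ is a polynomial, and*
$$h^{i,j}_{st}(\bar Y)=h^{d-i,j}(V)\qquad\text{for all } i,j.$$

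This is a special case of Theorem B in §2. We do not claim that $\bar Y$ can be chosen smooth.

**Previous results.** Batyrev and Borisov [BB] proved the duality for general complete intersections given by nef partitions in toric Fano varieties; see [HL] for a recent toric generalization. The coefficients of $Y$ are special, and $Y$ is in general degenerate with respect to its Newton polytopes, so these theorems do not apply. Threefolds were treated by conifold transitions in [BCKS]; see also [Mi]. Coates, Doran and Kalashnikov [CDK] proposed another candidate mirror for hypersurfaces. Salerno, Whitcher and Yu [SWY] showed that it fails the Hodge-number test for $Gr(2,4)$ and $Gr(2,5)$.

Mirror symmetry for the quantum connection of the ambient space is known by Marsh–Rietsch [MR], Lam–Templier [LT] and Chow [Ch]. In the minuscule case its irregular Hodge numbers were computed in [QSS]. These results concern the ambient cohomology, not the vanishing cohomology of $V$. To my knowledge, the duality in arbitrary dimension was open even for hypersurfaces in Grassmannians.

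**Method.** Our computation has a parallel in work of Przyjalkowski and Shramov [PS]. They count the crepant divisors of a mirror stratum by stratum, using the local models
$$a_1^{d_1}\cdots a_k^{d_k}=\lambda x_1\cdots x_s .$$
A stratum contributes $\binom{e-1}{s}=h^0(\mathbb P^s,K(e))$, and inclusion–exclusion turns the total into one Hodge number of a Fano complete intersection. They ask whether motivic integration could replace their resolution.

We work with a non-archimedean volume, in the spirit of [Ba2, It]. Their binomial hypersurface is the case $X=\mathbb P^s$ of a degeneration attached to any flag variety $X$ (§7). For $X=\mathbb P^s$, their binomial coefficient is the leading coefficient of our local contribution. In general we compute that contribution without a resolution, and find a twisted $\chi_y$-genus of $X$ (§4). Summing the contributions produces the Koszul formula for $V$ (§5). As in [DK], a weight bound and Poincaré duality then determine all Hodge numbers (§6).

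## 2. The general theorem

Let $G$ be a split simple adjoint group. Fix opposite Borel subgroups $B=TU$ and $B_-$, with simple roots $\Pi$, Weyl group $W$, and half-sum of positive roots $\rho$. Let $P=LN$ and $P_-=LN_-$ be opposite standard parabolics, and let $\Pi_L$ be the simple roots of $L$.

Let $X=G^\vee/P^\vee$ be the Langlands dual complex flag variety, of dimension $n=\dim N$. Cocharacters $\lambda$ of the centre $Z(L)$ correspond to line bundles $\mathcal L_\lambda$ on $X$. The bundle is ample when $\langle\lambda,\alpha\rangle>0$ for all $\alpha\in\Pi\setminus\Pi_L$.

Let $w_0\in W$ and $w_L\in W_L$ be the longest elements. Put
$$w=w_Lw_0,\qquad U_L=U\cap L,\qquad U'=wUw^{-1}=U_LN_- .$$
The simple roots of $U'$ are $\Pi_L\sqcup\Pi'$, where $\Pi'=-w_L(\Pi\setminus\Pi_L)$. Let $o$ be the base point of $\mathcal B=G/B_-$, and put $o'=wo$. We identify $U$ and $U'$ with the open cells $Uo$ and $U'o'$.

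Rietsch's mirror of $X$ [Ri, LT] is the smooth affine $n$-fold
$$M=\{(u,u')\in U\times N_-:\ uo=u'o'\}.$$
Put $A=\Pi\sqcup\Pi'$. Let $f_a$ be the simple root coordinate of $u$ for $a\in\Pi$, and of $u'$ for $a\in\Pi'$. The superpotential is a linear combination of the $f_a$ with nonzero coefficients.

For $z\in\mathbb G_m^A$, define $h,h'\in T$ by $a(h)=z_a$ for $a\in\Pi$, and $a(h')=z_a$ for $a\in\Pi_L\sqcup\Pi'$. Then
$$t(z):=h/h'=\prod_a\lambda_a(z_a)\in Z(L)$$
for certain cocharacters $\lambda_a$. Explicitly, let $\alpha\in\Pi\setminus\Pi_L$. If $a\in\Pi$, then $\langle\lambda_a,\alpha\rangle$ is the coefficient of $a$ in $w_L\alpha$. If $a\in\Pi'$, it is $\delta_{a,-w_L\alpha}$. The sum $\sum\lambda_a=\rho^\vee-w\rho^\vee$ corresponds to $-K_X$.

Fix a partition $A=A_1\sqcup\dots\sqcup A_r$ such that each $\Lambda_j=\sum_{a\in A_j}\lambda_a$ gives an **ample** bundle $\mathcal L_j$. The choice $r=1$ is always allowed. Fix any $c_a\in\mathbb C^*$, and put
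$$F_j=\sum_{a\in A_j}c_af_a,\qquad F=(F_1,\dots,F_r):M\to\mathbb A^r .$$

**Theorem B.** *Let $V\subset X$ be a smooth complete intersection of sections of $\mathcal L_1,\dots,\mathcal L_r$, of dimension $d=n-r\ge1$. For general $y$, the fibre $Y=F^{-1}(y)$ is irreducible and is an open subset of a Calabi–Yau model $\bar Y$. Moreover*
$$E_{st}(\bar Y;u,v)=(-u)^dE(V;u^{-1},v).$$

Here $E$ is the Hodge–Deligne polynomial.

*Deduction of Theorem A.* For $X=Gr(k,m)$, the set $A$ has $m$ elements and each $\lambda_a$ gives $\mathcal O(1)$. By [MR] (see also [RW]), for suitable $c_a$ the function $\sum c_af_a$ restricts to $\sum p_a$ on an open torus of $M$. The coordinate $x_{ij}$ is the ratio of the Plücker coordinates of the rectangles $i\times j$ and $(i-1)\times(j-1)$. Its $T$-weight is a function of $i$ plus a function of $j$, so each $p_a$ is a $T$-eigenfunction. The $m$ functions $c_af_a$ have distinct weights, so they are the $p_a$ in some order. Now apply Theorem B. ∎

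### Rescaling and the volume form

On $Uo\cap U'o'$, the invariant volume forms satisfy $du'=\pm\Delta^2du$. Here $\Delta(u')$ is the generalized minor of weight $\rho$ whose nonvanishing expresses $u'o'\in Uo$; it is left $U_L$-invariant. Let $\omega$ be the invariant volume form of $N_-$ divided by $\Delta$. It is a nowhere vanishing form on $M$, defined over $\mathbb Z$.

For $t\in Z(L)$, define $M_t\subset U\times N_-$ and $\widetilde M_t\subset U\times U'$ by the equation $uo=tu'o'$. Thus $\widetilde M_t$ is open in the graph $\{(tx,x)\}\subset\mathcal B^2$. The isomorphism
$$U_L\times(U\times N_-)\to U\times U',\qquad(l,u,u')\mapsto(lu,lu')\tag{1}$$
identifies $U_L\times M_t$ with $\widetilde M_t$. Pull $\omega$ back to $M_t$ by $(u,u')\mapsto(u,tu't^{-1})$. Then on $\widetilde M_t$ we have
$$(dl\wedge\omega)^{\otimes2}=\pm(2\rho)(t)^{-1}\,du\otimes du'.\tag{2}$$
Since $\rho+w\rho=2\rho_L$, this shows that $\omega$ is $T$-invariant.

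Embed $\mathbb G_m^r$ in $\mathbb G_m^A$ using the partition, and put $z\cdot(u,u')=(huh^{-1},h'u'h'^{-1})$. This *rescaling* maps $M_t$ to $M_{t\,t(z)}$, preserves $\omega$, and multiplies $F_j$ by $z_j$. The diagonal $\mathbb G_m$ acts on root coordinates of $U$ and $U'$ with positive weights, namely the heights in the respective groups.

## 3. No stationary points at infinity

Let $\Phi=\sum c_af_a$, now with arbitrary invertible coefficients. Extend it $U_L$-invariantly to $U\times U'$ using (1). Then $\Phi=\xi(u)-\xi'(u')$, where $\xi$ and $\xi'$ are nondegenerate additive characters that agree on $U_L$.

A *move* for $t$ is one of the following one-parameter subgroups of $G\times G$:
$$\big(x_\gamma(\gamma(t)b),\,x_\gamma(b)\big)\ \ (\gamma>0),\qquad\big(x_\gamma(b),\,x_\gamma(\gamma(t)^{-1}b)\big)\ \ (\gamma<0),\qquad\big(\eta(b),\eta(b)\big).$$
Here $x_\gamma$ is a root subgroup and $\eta$ is a fundamental coweight. Every element $(g,g')$ of a move satisfies $gt=tg'$, so it preserves the graph of $t$.

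The moves depend polynomially on the numbers $\alpha(t)$, $\alpha\in\Pi\setminus\Pi_L$. Setting these numbers to zero gives the *limit moves*. Their generators span the sum of $\mathfrak n_-\oplus0$, $0\oplus\mathfrak n$ and the diagonal copy of $\mathfrak l$.

**Lemma 1.** *Suppose the characteristic is zero or sufficiently large. At each point of $U\times U'$ outside the diagonal copy of $U_L$, the derivative of $\Phi$ along some limit move is nonzero.*

*Proof.* The counterexamples, including the coefficients $c_a$, form a scheme of finite type over $\mathbb Z$. So it suffices to treat characteristic zero.

The Killing form represents $d\xi$ and $d\xi'$ by regular nilpotent elements $e$ and $e'$. They are sums of root vectors for the negatives of the simple roots of $U$ and $U'$. They have the same $\mathfrak l$-component $e_L$, which is regular nilpotent in $\mathfrak l$. The derivative of $\Phi$ along $(\theta,\theta')\in\mathfrak g^2$ is
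$$\langle\mathrm{Ad}(u)e,\theta\rangle-\langle\mathrm{Ad}(u')e',\theta'\rangle .$$
Suppose it vanishes for all limit moves. Then $\mathrm{Ad}(u)e\in\mathfrak p_-$ and $\mathrm{Ad}(u')e'\in\mathfrak p$, and their $\mathfrak l$-components agree.

The only Borel subalgebra containing $\mathrm{Ad}(u)e$ is $\mathrm{Ad}(u)\mathfrak b_-$. It must therefore lie in $\mathfrak p_-$, so $u\in P_-\cap U=U_L$. Similarly $u'\in U_L$. Finally, $\mathrm{Ad}(u)e_L=\mathrm{Ad}(u')e_L$ forces $u=u'$, by the same uniqueness in $\mathfrak l$. ∎

From now on, all finite fields have sufficiently large characteristic. Put $K=\mathbb F_q((\pi))$ and $O=\mathbb F_q[[\pi]]$, with $|\pi|=q^{-1}$ and $\mathrm{vol}(O)=1$. Fix a nontrivial additive character $\psi_0$ of $\mathbb F_q$, and put $\psi(\sum a_i\pi^i)=\psi_0(a_{-1})$. On $U\times N_-$ put $\|x\|=\max|x_\gamma|^{1/\mathrm{ht}\,\gamma}$. Then $\|\zeta\cdot x\|=|\zeta|\,\|x\|$ for scalars $\zeta$.

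The next lemma is a stability statement of the kind known for $p$-adic Bessel integrals [LM].

**Lemma 2.** *Let $c_a\in O^*$, and let $t\in Z(L)(K)$ satisfy $|\alpha(t)|\le1$ for all $\alpha\in\Pi$. For every $\varrho>1$,*
$$\int_{x\in M_t(K),\ \|x\|=\varrho}\psi(\pi^{-1}\Phi)\,|\omega|=0 .$$

*Proof.* We may assume the shell is nonempty. Choose $\zeta$ in a finite extension of $K$ with $|\zeta|=1/\varrho$. Consider the points $x\in\widetilde M_t(K)$ for which $\zeta\cdot x$ is integral, with reduction outside the diagonal $U_L$. By (1), they form the product of the shell with a compact open subgroup of $U_L(K)$. So it suffices to prove vanishing, for the measure $|dl\wedge\omega|$, on the subset $\Sigma$ where the reduction has a fixed value $\bar x$.

The moves for $t\,t(\zeta)$ reduce to the limit moves. By Lemma 1, choose one, $\mathsf m(b)$, along which $\Phi$ has nonzero derivative at $\bar x$. For a torus move, use $1+b$ as the argument. For $|b|<1$, the element $\mathsf m(b)$ preserves the residue disc of $\bar x$, and its Jacobians for $du$ and $du'$ are units.

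Undoing the rescaling turns $\mathsf m(b)$ into a move for $t$ with parameter $\epsilon b$, for a constant $\epsilon$. The parameters with $|b|<1$ and $\epsilon b\in K$ form a compact group $H$. It acts on $\Sigma$, and it preserves the measure by (2).

Fix $x\in\Sigma$. The function $\Phi(\mathsf m(b)(\zeta\cdot x))$ is an integral power series in $b$ with unit linear coefficient. Since $\Phi(x)=\zeta^{-1}\Phi(\zeta\cdot x)$, the map
$$H\to K,\qquad h\mapsto\Phi(hx)-\Phi(x)$$
multiplies the distances $|b-b'|$ by exactly $\varrho$. An isometric self-map of a compact disc is a measure-preserving bijection. Hence our map carries Haar measure to a Haar measure on $\{s\in K:|s|<\varrho\}$. This group contains $O$, so $\psi(\pi^{-1}\,\cdot\,)$ is nontrivial on it. Averaging over $H$ gives zero. ∎

Write $\mathrm{AS}(\Phi)$ for the $\ell$-adic Artin–Schreier sheaf of $\psi_0(\Phi)$. The next argument follows the pattern of the toric case [DL1]. For minuscule $X$, compare [HNY, LT]; see [CGZ] for related work.

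**Lemma 3.** *For $c_a\in\mathbb F_q^*$, we have $H^i_c(M_{\overline{\mathbb F}_q},\mathrm{AS}(\Phi))=0$ for $i>n$.*

*Proof.* Let $\mathcal C\subset U\times N_-\times\mathbb A^1$ be the closure of $\{(\zeta\cdot x,\zeta):x\in M,\ \zeta\ne0\}$. The stack $[(\mathcal C\setminus0)/\mathbb G_m]$ is closed in a weighted projective stack. So it is a proper Deligne–Mumford stack. Let $j$ be the inclusion of its open substack $\{\zeta\ne0\}=M$.

We show that $j_!\mathrm{AS}(\Phi)=Rj_*\mathrm{AS}(\Phi)$. This gives $H^i_c=H^i$, and $H^i$ vanishes for $i>n$ because $M$ is affine.

The assertion is smooth-local. We check it for $\mathrm{AS}(\Phi/\zeta)$ at a point $p$ of $U_L\times(\mathcal C\setminus0)$ with $\zeta(p)=0$. This space is open in the closure of the family of graphs of $t(\zeta)$. The moves for $t(\zeta)$ act on that closure and preserve $\zeta$.

By Lemma 1, choose a move $H$ along which $\Phi$ has nonzero derivative at $p$. Let $\Sigma$ be the slice $\{\Phi=\Phi(p)\}$. The action map from $H\times\Sigma$ is étale at $(1,p)$. Indeed, this holds in the smooth ambient space $\mathcal B^2\times\mathbb A^1$, and the closure is $H$-stable. The map $(h,\sigma)\mapsto(\Phi(h\sigma),\sigma)$ to $\mathbb A^1\times\Sigma$ is also étale there.

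We are thus reduced to the sheaf $\mathrm{AS}(s/\zeta)$ on $\mathbb A^1_s\times(\Sigma\setminus\{\zeta=0\})$. Up to shift, its two extensions are the two Fourier transforms, relative to $\Sigma$, of the constant sheaf on $\{b\zeta=1\}\subset\mathbb A^1_b\times\Sigma$. They agree, because the Fourier transforms with and without proper supports agree [KL, §2]. ∎

## 4. The local contribution

Write $\chi_\tau(X,\mathcal L)=\sum_i\tau^i\chi(X,\Omega^i\otimes\mathcal L)$. Let $W(\tau)$ and $W_L(\tau)$ be the Poincaré polynomials of the Weyl groups, and put
$$\mathsf b(\tau)=W(\tau)/W_L(\tau)=\sum_ib_{2i}(X)\tau^i,\qquad\mathsf H(\lambda)=(-1)^n\chi_{-q}(X,\mathcal L_\lambda).$$
The function $\mathsf H$ is polynomial in $\lambda$, and $\mathsf H(0)=(-1)^n\mathsf b(q)$.

**Proposition 4.** *Let $\mathcal L_\lambda$ be ample, $t=\lambda(\pi)$, and $c_a\in O^*$. Then*
$$q^n\int_{x\in M_t(K),\ \|x\|\le1}\psi(\pi^{-1}\Phi)\,|\omega|=\mathsf H(\lambda).$$
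*The volume of the domain is bounded by a polynomial in $\lambda$.*

*Proof.* **Step 1: a matrix coefficient.** The group $G(K)$ acts unitarily on half-densities on $\mathcal B(K)$. This is the unramified principal series with trivial Satake parameter. Put
$$\phi=1_{U(O)}\,\psi(\pi^{-1}\xi)\,|du|^{1/2},\qquad\phi'=1_{U'(O)}\,\psi(\pi^{-1}\xi')\,|du'|^{1/2}.$$
Define $\beta(\phi_1,\phi_2)=\langle\phi_1,t\phi_2\rangle$. By (1) and (2), the integral equals $q^{\langle\lambda,\rho\rangle}\beta(\phi,\phi')$.

Vectors fixed by the first congruence subgroup are functions on $\mathcal B(\mathbb F_q)$, where each point has mass $q^{-\dim U}$. Both $\phi$ and $\phi'$ are unit vectors in this space. The form $\beta$ is invariant under the moves. So on this space it is invariant under $N_-(\mathbb F_q)$ in the first variable, under $N(\mathbb F_q)$ in the second, and under the diagonal action of $L(\mathbb F_q)$.

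**Step 2: the Steinberg representation.** In this step all groups mean their $\mathbb F_q$-points. The Steinberg representation $St$ consists of the functions that sum to zero on every fibre of each simple-root $\mathbb P^1$-fibration of $\mathcal B$. It contains $\phi$ and $\phi'$, since $\xi$ and $\xi'$ are nondegenerate. We use these standard facts (see [Ca, Ch. 6]):

- $St$ is irreducible, and its restriction to $U$ is the regular representation.
- $St^{N_-}$ and $St^N$ are both isomorphic to $St_L$.
- Let $\sigma_x$ be the orthogonal projection of the delta function at $x$ to $St$, scaled to norm one. It spans the line fixed by the stabilizer of $x$, and the finite Hecke algebra acts on this line by the sign character. In particular $\langle\sigma_o,\sigma_{o'}\rangle=(-q)^{-\ell(w)}=(-q)^{-n}$.

The projection of a delta function has squared norm $q^{-\dim U}\dim St/|\mathcal B|=1/W(q)$. Hence
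$$\langle\phi,\sigma_o\rangle=\langle\phi',\sigma_{o'}\rangle=q^{-\dim U}W(q)^{1/2}.$$
The same formula holds for the analogous vectors $\phi_L,\sigma_L\in St_L$, with $U_L$ and $W_L$ in place of $U$ and $W$.

Choose $L$-equivariant isometries $\iota:St_L\to St^{N_-}$ and $\iota':St_L\to St^N$ that send $\sigma_L$ to $\sigma_o$ and $\sigma_{o'}$. Each character of $U_L$ occurs once in $St_L$. So the $N_-$-average of $\phi$ is a multiple of $\iota\phi_L$, and the $N$-average of $\phi'$ is a multiple of $\iota'\phi_L$. Pairing with $\sigma_o$ and $\sigma_{o'}$ shows that both multiples equal $q^{-n}\mathsf b(q)^{1/2}$. Schur's lemma now gives
$$\beta(\phi,\phi')=q^{-2n}\mathsf b(q)\,\beta(\sigma_o,\sigma_{o'}).$$
The $N$-average of $\sigma_o$ is fixed by the stabilizer of $o'$, so it equals $(-q)^{-n}\sigma_{o'}$. Therefore
$$\beta(\phi,\phi')=(-q)^{-n}\mathsf b(q)\,\langle\sigma_o,t\sigma_o\rangle.\tag{3}$$

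**Step 3: Macdonald's formula.** Consider the extended affine Hecke algebra with relations $(T_i-\mathsf v)(T_i+\mathsf v^{-1})=0$ and Bernstein elements $\theta_\lambda$. Let $e_+$ and $e_-$ be the trivial and sign idempotents of its finite subalgebra. Macdonald's formula [NR, §2] states that
$$e_+\theta_\lambda e_+=\frac{P_\lambda(\theta;\mathsf v^{-2})}{\mathsf b(\mathsf v^{-2})}\,e_+,\qquad P_\lambda(\theta;\tau)=\sum_{x\in W/W_L}x\Big(\theta_\lambda\prod_{\gamma}\frac{1-\tau\theta_{-\gamma^\vee}}{1-\theta_{-\gamma^\vee}}\Big),$$
where $\gamma$ runs over the roots of $N$.

The defining relations of the algebra involve only $\mathsf v-\mathsf v^{-1}$. So $\mathsf v\mapsto-\mathsf v^{-1}$ defines an automorphism that fixes every $T_i$ and $\theta_\lambda$ and exchanges $e_+$ and $e_-$. Thus the same formula holds for $e_-$, with $\mathsf v^2$ in place of $\mathsf v^{-2}$.

Now take $\mathsf v=q^{1/2}$. The Iwahori double coset of $t$ has volume $q^{2\langle\lambda,\rho\rangle}$. Between the idempotents, its characteristic function acts as $q^{\langle\lambda,\rho\rangle}\theta_\lambda$. On our principal series, the central element $P_\lambda(\theta;\tau)$ acts by its value at $\theta=1$. By the Atiyah–Bott fixed point formula on $X$, that value is $\chi_{-\tau}(X,\mathcal L_\lambda)$. Since $e_-\sigma_o=\sigma_o$, we obtain
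$$\langle\sigma_o,t\sigma_o\rangle=q^{-\langle\lambda,\rho\rangle}\chi_{-q}(X,\mathcal L_\lambda)/\mathsf b(q).$$
Together with (3), this proves the formula.

Finally, $|\phi|$ and $|\phi'|$ are bounded by the spherical vector $\mathbf 1$. So the volume is at most $q^{\langle\lambda,\rho\rangle}\langle\mathbf 1,t\mathbf 1\rangle$. By the formula for $e_+$, this is a constant times $\chi_{-1/q}(X,\mathcal L_\lambda)$. ∎

## 5. Summing the contributions

Let $F$ have coefficients in $\mathbb F_q^*$. For $y\in(\mathbb F_q^*)^r$ and $k\ge0$, put
$$\nu_k(y)=q^n\,\mathrm{vol}\{x\in M(K):F(x)\in\pi^{-k}(y+\pi O^r)\}.$$
Put also
$$S(y)=\sum_{\sigma\in(\mathbb F_q^*)^r}\ \sum_{x\in M(\mathbb F_q)}\psi_0\big(\sigma\cdot(F(x)-y)\big),\qquad\Theta(q)=(-1)^d\big(\chi_{-q}(V)-q^{-r}\mathsf b(q)\big).$$

**Theorem 5.** *These volumes are finite, and*
$$\nu_0(y)=\Theta(q)+q^{-r}S(y),\qquad\nu_k(y)=(-1)^d\chi_{-q}\big(V,K_X^{-k}|_V\big)\quad(k\ge1).$$

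*Proof.* For $\kappa\in\mathbb Z_{\ge0}^r$, let $\Sigma_\kappa=\prod_j\pi^{\kappa_j-1}O^*$. For $s\in\Sigma_\kappa$ we have $s\cdot F(x)=\pi^{-1}\Phi(\pi^\kappa\cdot x)$, where $\Phi$ has unit coefficients. By Lemma 2,
$$\mathcal I(s)=q^n\int_{\|\pi^\kappa\cdot x\|\le\varrho}\psi(s\cdot F)\,|\omega|$$
is independent of $\varrho\ge1$. If $\kappa\ne0$, it equals $\mathsf H(\sum\kappa_j\Lambda_j)$, by ampleness and Proposition 4. If $\kappa=0$, it equals $\sum_{x\in M(\mathbb F_q)}\psi_0(\sigma\cdot F(x))$, where $\sigma=\pi s\bmod\pi$.

*A growth bound.* Put $F_0=\sum F_j$. For integers $R>m\ge0$,
$$\mathrm{vol}\{|F_0|\le q^m,\ \|x\|\le q^R\}=q^m\int_{|s|\le q^{-m}}\int_{\|x\|\le q^R}\psi(sF_0)\,|\omega|\,ds .$$
By the volume bound in Proposition 4, the part with $|s|\le q^{-R}$ tends to zero as $R\to\infty$. If $s$ has valuation $i-1$ with $m<i\le R$, the inner integral is $q^{-n}\mathsf H(i\sum\Lambda_j)$, a polynomial in $i$. Let $R\to\infty$. It follows that $\mathrm{vol}\{|F_0|\le q^m\}$ is finite and grows polynomially in $m$. The same is then true of $\mathrm{vol}\{\max_j|F_j|\le q^m\}$.

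*Fourier inversion.* The indicator function of $\pi^{-k}(y+\pi O^r)$ is
$$g(z)=q^{(k-1)r}\int_{|s_j|\le q^{1-k}}\psi\big(s\cdot(z-\pi^{-k}y)\big)\,ds .$$
Let $g_\kappa$ be the part coming from $\Sigma_\kappa$. It is bounded and compactly supported, so $g_\kappa\circ F$ is integrable. We compute its integral by exhausting $M(K)$ with the compact sets $\{\|\pi^\kappa\cdot x\|\le\varrho\}$ and applying Fubini's theorem on each.

For $m>k$, the error $g-\sum_{k\le\kappa_j\le m}g_\kappa$ is $O(q^{-m})$ and is supported in $\{\max|z_j|\le q^m\}$. By the growth bound, its contribution tends to zero. Therefore
$$\nu_k(y)=q^{(k-1)r}\sum_{\kappa_j\ge k}\int_{\Sigma_\kappa}\mathcal I(s)\,\psi(-\pi^{-k}s\cdot y)\,ds.\tag{4}$$

*Summation.* The integral of $\psi(-\pi^{-k}s_jy_j)$ over $\pi^{k+i-1}O^*$ is $q^{-k}\varepsilon_i$, where $\varepsilon_0=-1$ and $\varepsilon_i=(q-1)q^{-i}$ for $i\ge1$. Line bundles are unipotent in $K_0(X)\otimes\mathbb R$, and there
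$$\sum_{i\ge0}\varepsilon_i\mathcal L^i=-q\,\frac{1-\mathcal L^{-1}}{1-q\mathcal L^{-1}} .$$
So for $k\ge1$, formula (4) becomes
$$\nu_k(y)=(-1)^{n+r}\chi\Big(X,\ K_X^{-k}\cdot\sum_i(-q)^i\Omega_X^i\cdot\prod_j\frac{1-\mathcal L_j^{-1}}{1-q\mathcal L_j^{-1}}\Big).$$
By the Koszul resolution of $\mathcal O_V$ and the conormal sequence, this is $(-1)^d\chi_{-q}(V,K_X^{-k})$.

For $k=0$ the same calculation applies, except for the term $\kappa=0$. That term is $q^{-r}S(y)$ instead of $(-q)^{-r}\mathsf H(0)=(-1)^dq^{-r}\mathsf b(q)$. ∎

For example, take $X=\mathbb P^2$ and $r=1$. The theorem gives $\nu_0=\#Y(\mathbb F_q)+3$ and $\nu_k=9k(q-1)$. These agree with the three points at infinity of the mirror elliptic curve and with its $I_9$ fibre.

## 6. The Hodge numbers

We return to $\mathbb C$. Choose a smooth projective compactification $\overline M$ of $M$, with simple normal crossing boundary $\bigcup D_i$, such that $F$ extends to a morphism $\overline M\to\mathbb P^r$. Put $a_i=1+\mathrm{ord}_{D_i}\omega$. Write $D_I$ and $D_I^\circ$ for the closed and open strata, including $I=\emptyset$.

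Call $D_i$ *horizontal* if it dominates $\mathbb P^r$. Choose a dense open set $\mathcal U\subset\mathbb G_m^r$ over which all strata are smooth and only horizontal divisors occur. Fix a general $y\in\mathcal U$. The fibre $\overline M_y$ is a smooth compactification of $Y$. The form $\omega_y=\omega/(dF_1\wedge\dots\wedge dF_r)$ has order $a_i-1$ along $D_{i,y}$.

Spread all these data out over a finitely generated ring $R\subset\mathbb C$, inverting small primes. We use two standard comparison results [Ka, It].

- **(C1)** An integer linear relation between point counts of $R$-varieties that holds for all $R\to\mathbb F_q$ also holds for their $E$-polynomials. Under this comparison $q$ becomes $uv$.
- **(C2)** Suppose two smooth projective $R$-schemes have equal Frobenius traces on $H^m$ for all $R\to\mathbb F_q$. Then they have the same Hodge numbers in degree $m$. (Specialize to a number field, then apply Chebotarev's theorem and the Hodge–Tate decomposition.)

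Integrate $|\omega|$ over the residue discs of $\overline M(O)$. Since $\nu_0$ is finite for all $q$, every horizontal divisor has $a_i>0$. So **$\omega_y$ is holomorphic on $\overline M_y$**. Put
$$\mathsf w_I(q)=\prod_{i\in I}\frac{q-1}{q^{a_i}-1}.$$
The same integration gives
$$\nu_0(y')=\sum_I\#D^\circ_{I,y'}(\mathbb F_q)\,\mathsf w_I(q)\qquad\text{for }y'\in\mathcal U(\mathbb F_q).\tag{5}$$

Define
$$\mathcal E(u,v)=\sum_IE(D^\circ_{I,y})\,\mathsf w_I(uv)=\sum_IE(D_{I,y})\prod_{i\in I}\Big(\frac{uv-1}{(uv)^{a_i}-1}-1\Big).\tag{6}$$
As in [Ba1], the second expression and Poincaré duality for the $D_{I,y}$ give
$$\mathcal E(u,v)=(uv)^d\,\mathcal E(u^{-1},v^{-1}).\tag{7}$$

**Lemma 6.** *The function $\mathcal E-\Theta(uv)$ is a Laurent polynomial whose monomials have total degree at most $d$.*

*Proof.* Inclusion–exclusion gives
$$S(y)=\sum_{J\subset\{1,\dots,r\}}(-1)^{r-|J|}q^{|J|}\,\#\{x\in M(\mathbb F_q):F_j(x)=y_j\text{ for }j\in J\}.$$
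So Theorem 5, formula (5) and (C1) show that $\mathcal E$ is a Laurent polynomial.

Fix $R\to\mathbb F_q$. Let $\mathcal K$ be the direct image with proper supports of $\mathrm{AS}(\sigma\cdot F)$ under the projection $\mathbb G_m^r\times M\to\mathbb A^r$. By Lemma 3, $\mathcal K$ lies in degrees at most $n$. Hence it lies in perverse degrees at most $n+r$. The Fourier transform is perverse exact [KL]. Therefore, for $y'$ in a dense open subset of $\mathcal U_{\mathbb F_q}$,
$$H^i_c\big(\mathbb G_m^r\times M,\ \mathrm{AS}(\sigma\cdot(F-y'))\big)=0\qquad\text{for }i>n+r .$$
By Deligne's theorem, $H^i_c$ has weights at most $i$. So for such $y'$, as $\mathbb F_{q'}$ ranges over the extensions of its residue field,
$$\nu_0(y')-\Theta(q')=q'^{\,-r}S(y')=O(q'^{\,d/2}).\tag{8}$$

Let $Q(q)=q^r\prod(q^{a_i}-1)$, the product being over horizontal divisors, and let $e=\deg Q$. Rewriting (5) with closed strata gives
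$$Q(q')\big(\nu_0(y')-\Theta(q')\big)=\#Z_{1,y'}(\mathbb F_{q'})-\#Z_{2,y'}(\mathbb F_{q'})$$
for smooth projective families $Z_1,Z_2$ over $\mathcal U_R$. Their components are products of projective spaces with closed strata or with the base.

By (8) and the Weil conjectures, the Frobenius eigenvalues on $H^m(Z_{1,y'})$ and $H^m(Z_{2,y'})$ agree for $m>2e+d$. These cohomology sheaves are lisse. By Chebotarev's theorem, the agreement extends from the dense open subset to all of $\mathcal U_{\mathbb F_q}$, including the reduction of $y$. Now (C2) shows that $Q(uv)(\mathcal E-\Theta(uv))$ has total degree at most $2e+d$. ∎

**Lemma 7.** *We have $\mathcal E(u,1)=(-1)^d\chi_{-u}(V)$.*

*Proof.* Let $Z$ be the fibre over $[y]$ of the projection $\overline M\setminus F^{-1}(0)\to\mathbb P^{r-1}$. Since $y$ is general, $Z$ is smooth and transverse to all strata. The map $g=y_1/F_1:Z\to\mathbb A^1$ is projective, with $g^{-1}(1)=\overline M_y$. Write $g^*(0)=\sum m_iD_i|_Z$.

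Let $I$ be a set of indices with $m_i=0$, and let $J$ be a nonempty set of indices with $m_i>0$. If $D^\circ_{I\cup J}\cap Z$ is nonempty, the divisors in $I$ dominate $\mathbb A^1$ and so are horizontal. Near this stratum $g=\epsilon\prod_{i\in J}x_i^{m_i}$, with $\epsilon$ a unit. Let $\widetilde D_{I,J}$ be its usual cyclic cover, given locally by $\epsilon\,\eta^{\gcd(m_i:\,i\in J)}=1$.

For $k\ge1$, the set defining $\nu_k(y)$ consists of the points that reduce into $Z$ and have $g\in\pi^k(1+\pi O)$. Integrating over residue discs gives
$$\sum_{k\ge1}\nu_k(y)\,\mathsf T^k=\sum_{I,J}\#\widetilde D_{I,J}(\mathbb F_q)\,(q-1)^{|J|-1}\,\mathsf w_I(q)\prod_{i\in J}\frac{q^{-a_i}\mathsf T^{m_i}}{1-q^{-a_i}\mathsf T^{m_i}} .$$
Evaluate these rational functions at $\mathsf T=\infty$. For any polynomial $p$, the rational function $\sum_{k\ge1}p(k)\mathsf T^k$ takes the value $-p(0)$ there. Theorem 5 and (C1) therefore give
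$$\sum_{I,J}E(\widetilde D_{I,J})\,(1-uv)^{|J|-1}\,\mathsf w_I(uv)=(-1)^d\chi_{-uv}(V).\tag{9}$$

We now use the motivic nearby fibre formula [DL2, §3.5], [PSt, §11.2]. For a projective degeneration with smooth total space and simple normal crossing special fibre, $\sum_JE(\widetilde D_J)(1-uv)^{|J|-1}$ is the $E$-polynomial of the limit mixed Hodge structure. At $v=1$ it agrees with the $E$-polynomial of a smooth fibre, because the ranks of the Hodge filtration do not change in the limit.

Apply this to $g$ on each closed stratum $D_I\cap Z$, and use inclusion–exclusion. For each $I$ we get
$$\sum_JE(\widetilde D_{I,J};u,1)(1-u)^{|J|-1}=E(D^\circ_{I,y};u,1).$$
Setting $v=1$ in (9) proves the lemma. ∎

**Proposition 8.** *We have $\mathcal E=(-u)^dE(V;u^{-1},v)$, and $Y$ is nonempty and irreducible.*

*Proof.* By the Lefschetz hyperplane theorem and Poincaré duality,
$$E(V)=\sum_{i=0}^d\mu_i(uv)^i+(-1)^d\sum_{i=0}^dh_iu^{d-i}v^i .$$
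Here $\mu_i=\mu_{d-i}$, $h_i=h_{d-i}$, and $\mu_i=b_{2i+2r}(X)$ for $i\ge d/2$. Hence
$$\mathcal E':=(-u)^dE(V;u^{-1},v)=\sum h_i(uv)^i+(-1)^d\sum\mu_iu^{d-i}v^i .$$
This polynomial satisfies (7), and $\mathcal E'(u,1)=(-1)^d\chi_{-u}(V)$. Moreover $\Theta(q)-\sum h_iq^i$ involves only powers $q^i$ with $i<d/2$. So $\mathcal E'-\Theta(uv)$ has total degree at most $d$.

By Lemma 6, $\mathcal E-\mathcal E'$ is a Laurent polynomial of total degree at most $d$. By (7), it is homogeneous of degree $d$. By Lemma 7, it vanishes at $v=1$. Therefore it is zero.

Finally, (6) gives $E(\overline M_y;u,0)=\mathcal E(u,0)=1+(-u)^d$. So $\overline M_y$ is nonempty and connected. ∎

## 7. The Calabi–Yau model

Let $\mathcal M\subset U\times N_-\times\mathbb A^r$ be the closure of $\{(z\cdot x,z)\}\cong M\times\mathbb G_m^r$. For $X=\mathbb P^n$, this is the binomial hypersurface $\prod f_a=\pm\prod z_j^{d_j}$ of [PS].

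**Lemma 9.** *The variety $\mathcal M$ is smooth in codimension one, and $\omega\wedge dz_1\wedge\dots\wedge dz_r$ has order zero along every divisor.*

*Proof.* By (1), $U_L\times\mathcal M$ is open in the closure $\Gamma\subset\mathcal B^2\times\mathbb A^r$ of the family of graphs of $t(z)$. This is a degeneration of the diagonal of the kind studied by Brion [Br]. We prove the facts we need directly.

For $\sigma\in W$, use root coordinates on both factors of $(\sigma Uo)^2$. In this chart, $\Gamma$ is given by
$$x_\gamma=\gamma(t(z))\,x'_\gamma\quad(\gamma>0),\qquad x'_\gamma=\gamma(t(z))^{-1}x_\gamma\quad(\gamma<0).$$
So it is an affine space over $\mathbb A^r$. Exactly one root from each pair $\pm\gamma$ occurs. Hence the relative coordinate volume form $\vartheta$ satisfies
$$dx\otimes dx'=\pm(2\rho)(t(z))\,\vartheta^{\otimes2}.$$
By (2), $dl\wedge\omega$ is a unit multiple of $\vartheta$ on the part of the chart that lies in $U_L\times\mathcal M$.

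It remains to show that every divisor of $\Gamma$ over $\{\prod z_j=0\}$ meets one of these charts. All $\mathcal L_j$ are ample, so the fibre of a chart is the same over every point of $\{\prod z_j=0\}$. Let $C\subset\mathcal B^2$ be the union of the closures of these fibres.

Degenerate $C$ by a regular dominant cocharacter acting on the first factor. The charts show that the limit contains $\overline{B_-\sigma o}\times\overline{B\sigma o}$ for every $\sigma$. The classes of these varieties sum to the class of the diagonal. Thus the degree of $C$ is at least that of the diagonal.

Any flat limit of graphs, along an arc approaching $\{\prod z_j=0\}$, contains $C$ and has the degree of the diagonal. So its support is $C$. Every boundary point of $\Gamma$ lies on such a limit. Hence the boundary is $C\times\{\prod z_j=0\}$, and each of its components meets a chart. ∎

*Proof of Theorem B.* We use the effectivity of the different [Ko, §4.1] in the following form. Suppose a rational top form on a normal variety has no zeros along divisors, and has a simple pole along a divisor $S$. Then its residue has no zeros along divisors of the normalization of $S$.

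The functions $z_j(F_j(x)-y_j)=F_j(z\cdot x)-y_jz_j$ are regular on $\mathcal M$. Start with the form of Lemma 9. Divide by these functions one at a time, each time taking the residue along the components that meet $\{\prod z_j\ne0\}$. For general $y$ the poles there are simple.

Let $\mathcal Y$ be the normalization of the closure of $Y\times\mathbb G_m^r$ in $\mathcal M$. We conclude that
$$\Omega=\omega_y\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}$$
has no zeros along divisors of $\mathcal Y$.

The torus $\mathbb G_m^r$ acts on the affine variety $\mathcal Y$. All coordinates of $U\times N_-\times\mathbb A^r$ have nonzero weights in $\mathbb Z_{\ge0}^r$. Take the GIT quotient $p:\mathcal Y^{ss}\to\bar Y$ for a generic character in $\mathbb Z_{>0}^r$. It is a geometric quotient with finite stabilizers. The variety $\bar Y$ is normal and projective, and contains $Y$ as a dense open subset.

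The $r$ vector fields that generate the action are pointwise independent on the smooth part of $\mathcal Y^{ss}$. Contracting $\Omega$ with them gives $\pm p^*\omega_y$. If $\omega_y$ vanished along a divisor of $\bar Y$, then $\Omega$ would vanish along a divisor above it. So $\omega_y$ has no zeros on $\bar Y$.

By §6, $\omega_y$ is holomorphic on one smooth projective model of $Y$, hence on all of them. It follows that $\mathrm{div}_{\bar Y}\,\omega_y=0$ and that all discrepancies are nonnegative. Thus $\bar Y$ is a Calabi–Yau model.

The discrepancies of $\bar Y$ are the orders of $\omega_y$. By the change of variables formula [Ba1], $E_{st}(\bar Y)$ therefore equals the sum (6). Proposition 8 completes the proof. ∎
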